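\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{geometry}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Fin}{F_{\mathrm{in}}}
\newcommand{\Fout}{F_{\mathrm{out}}}

\title[The vibrating string on a general obstacle]{The vibrating string on a general obstacle: energy-conserving solutions, stability and non-uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a vibrating string that collides with a rigid obstacle. Schatzman proved in 1980 that there is a unique energy-conserving solution if the obstacle is concave. For other obstacles both existence and uniqueness have remained open, and we settle the two questions. We first prove that global energy-conserving solutions exist for all admissible data of finite energy and every piecewise $C^1$ obstacle, with no condition on its curvature. The construction also covers moving obstacles, external forces, and every restitution coefficient from sticky to elastic impacts. We then show that the class of solutions is closed under weak convergence in the energy space. Finally, we give a fixed $C^\infty$ obstacle and $C^\infty$ data for which uniqueness fails. The method has a parallel in the Lagrangian theory of sticky particles: we integrate the equation once and compare the reaction of the obstacle with that of a first order differential inclusion. Doing so in both directions of time turns the impact law into two inequalities that involve positions only, so that limits can be taken without strong convergence of the velocities.
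\end{abstract}

\maketitle

\section{Introduction}

A string that vibrates above a rigid profile is the simplest model of impact for an elastic continuum. If $u(t,x)$ is the displacement of the string and $\psi$ is the height of the obstacle, the motion obeys
\begin{equation}\label{eq:problem}
\begin{dcases}
u_{tt}-u_{xx}=\mu & \text{in } Q\coloneqq(0,\infty)\times(0,L),\\
u\geq\psi,\quad \mu\geq0,\quad \operatorname{supp}\mu\subset\{u=\psi\},\\
u(t,0)=u(t,L)=0,
\end{dcases}
\end{equation}
with initial data $(u,u_t)(0)=(u_0,u_1)$. The reaction $\mu$ is an unknown measure. System \eqref{eq:problem} does not say how the string rebounds, and one completes it with Newton's law
\begin{equation}\label{eq:newton}
(u-\psi)_t(t+,x)=-e\,(u-\psi)_t(t-,x)\qquad\text{at impacts},
\end{equation}
where $e\in[0,1]$ is the restitution coefficient. The impact is sticky for $e=0$ and elastic for $e=1$. For elastic impacts on a fixed obstacle, the usual weak form of \eqref{eq:newton} is the local conservation of energy,
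\begin{equation}\label{eq:conservation}
\partial_t\Big(\frac{u_t^2+u_x^2}{2}\Big)-\partial_x(u_tu_x)=0\qquad\text{in }\mathcal D'(Q).
\end{equation}

The study of this problem began with Amerio and Prouse \cite{AP}; see also \cite{Amerio} for the non-homogeneous equation and \cite{Citrini} for partially elastic impacts. The main result for data of finite energy is due to Schatzman \cite{S80}. She proved existence and uniqueness for \eqref{eq:problem}, \eqref{eq:conservation} when the obstacle is concave as seen from the string, that is, when $\psi''\geq0$. The curvature then carries the string away from the obstacle after a rebound. Without this sign, for instance for a string under gravity above a flat floor, the string falls back and impacts may accumulate.

For general obstacles, solutions to \eqref{eq:problem} have been obtained by penalisation \cite{BS,Maruo} and by time discretisation \cite{Kikuchi}. They are weak limits, and are not known to conserve energy or to obey a prescribed impact law. Bamberger and Schatzman \cite{BS} proved strong convergence of the penalisation for a flat obstacle. Fern\'andez-Real and Figalli \cite{FF} revisited Schatzman's theory and proved Lipschitz bounds, and Muha and Trifunovi\'c \cite{MT} treated inelastic contact for a viscoelastic string. Beyond the concave case, the existence of an energy-conserving solution is recorded as an open problem in \cite[Section 4]{BNO}, and again, together with uniqueness, in \cite[Section 4]{BLNO}. The difficulty is that \eqref{eq:conservation} is quadratic in the derivatives of $u$, while the energy estimate gives only weak convergence of these derivatives.

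Our approach has a parallel in the paper of Di Francesco, Fagioli and Iorio \cite{DFI} on sticky particles of two species, which builds on \cite{NS,BGSW}. There, a second order system with collisions is integrated once in time and becomes a first order differential inclusion for the positions. Limits are then taken at the level of positions, and for this reason the large damping limit in \cite{DFI} does not need well-prepared velocities. We integrate \eqref{eq:problem} once along the characteristics. The result is not a closed first order inclusion, but the impulse received by the string is \emph{at most} $1+e$ times the reaction of such an inclusion, driven by the incoming wave. Reversing time gives a second bound in terms of the outgoing wave. The key fact, Proposition \ref{prop:integrated}, is that these two bounds together are equivalent to the impact law. Both pass to uniform limits.

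We obtain the following results.
\begin{itemize}
\item[(i)] For every $e\in[0,1]$ and every piecewise $C^1$ obstacle there is a global solution obeying Newton's law. For $e=1$ it conserves energy, locally and globally. This is Theorem \ref{th:existence}, which also allows the obstacle to move.
\item[(ii)] Weak limits of such solutions obey Newton's law, even if the velocities oscillate. This is Theorem \ref{th:stability}.
\item[(iii)] Uniqueness fails, for every $e\in[0,1]$, for a fixed smooth obstacle, smooth data and no external force. This is Theorem \ref{th:nonuniqueness}.
\end{itemize}
The questions in \cite{BNO,BLNO} are also asked in higher dimensions and for fractional operators. Our arguments are one-dimensional and do not answer those versions, apart from the radial case in Remark \ref{rem:radial}. We also do not decide whether limits of the penalisation conserve energy.

Section \ref{sec:prelim} contains the assumptions, the notion of solution and the statements. In Section \ref{sec:law} we derive the integrated form of the impact law and the energy balance. Stability is proved in Section \ref{sec:stability} and existence in Section \ref{sec:existence}. Section \ref{sec:nonuniqueness} contains the counterexample to uniqueness.

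\section{Preliminaries and main results}\label{sec:prelim}

We fix the notation and the assumptions in Subsections \ref{sub:inclusion}--\ref{sub:assumptions}, define solutions in Subsection \ref{sub:solutions}, and state the theorems in Subsection \ref{sub:results}. We write $r^\pm=\max\{\pm r,0\}$.

\subsection{A first order differential inclusion}\label{sub:inclusion}
Let $F$ be absolutely continuous on an interval $[s_0,s_1]$, and let $F_*(s)\coloneqq\min_{[s_0,s]}F$. By Skorokhod's formula \cite{Skorokhod}, $y=F-F_*$ solves
\[
\dot y+\partial I_{[0,\infty)}(y)\ni\dot F,\qquad y(s_0)=0,
\]
where $I_{[0,\infty)}$ is the indicator function of convex analysis. The total reaction of the constraint is
\[
\cR[F]\coloneqq-\int_{s_0}^{s_1}\dot F_*\,ds=F(s_0)-\min_{[s_0,s_1]}F .
\]
We need two properties of $\cR$. First, it is continuous under uniform convergence. Second,
\begin{equation}\label{eq:records}
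-\int_Z\dot F\,ds\leq\cR[F]\qquad\text{for every measurable }Z\subset\{F=F_*\}.
\end{equation}
Indeed, $F_*$ is absolutely continuous and non-increasing, and $\dot F=\dot F_*$ a.e.\ on $\{F=F_*\}$.

\subsection{Characteristic variables}
We set
\[
\xi=\frac{t+x}{2},\qquad\eta=\frac{t-x}{2},\qquad V=u_\xi=u_t+u_x,\qquad W=u_\eta=u_t-u_x,
\]
so that $u_{tt}-u_{xx}=V_\eta=W_\xi$ and $dt\,dx=2\,d\xi\,d\eta$. We use the same letter for a function in both systems of coordinates. A \emph{rectangle} is a set $R=[\xi_0,\xi_1]\times[\eta_0,\eta_1]$, and
\[
D_Ru\coloneqq u(\xi_1,\eta_1)-u(\xi_0,\eta_1)-u(\xi_1,\eta_0)+u(\xi_0,\eta_0).
\]
The reflection $x\mapsto L-x$ exchanges the two families of characteristics. Each statement about $V$ on the lines $\xi=\mathrm{const}$ therefore has a \emph{mirror statement} about $W$ on the lines $\eta=\mathrm{const}$, and we prove only the first. The energy is
\[
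E(t)=\frac12\int_0^L(u_t^2+u_x^2)\,dx=\frac14\int_0^L(V^2+W^2)\,dx,
\]
and $E_0$ denotes the energy of the data $(u_0,u_1)$.

\subsection{Main assumptions}\label{sub:assumptions}
All obstacles $\psi=\psi(t,x)$ in this paper satisfy
\begin{equation}\label{L}
\psi\text{ is Lipschitz on bounded subsets of }\overline Q,\qquad\psi(t,0)\leq0,\quad\psi(t,L)\leq0.\tag{\textbf{L}}
\end{equation}
The obstacle is \emph{fixed} if it does not depend on $t$. On any bounded time interval under consideration, $\Lambda$ denotes a bound for $\abs{\psi_\xi}$ and $\abs{\psi_\eta}$.

We say that an inequality holds \emph{near} a set if it holds a.e.\ in a neighbourhood of that set relative to $\overline Q$. For $P\in\overline Q$, let $\Sigma_\xi(P)$ be the intersection of all intervals $[c_1,c_2]$ such that $c_1\leq\psi_\xi\leq c_2$ near $P$, and define $\Sigma_\eta(P)$ in the same way. If both intervals are single points, then $\psi$ is differentiable at $P$ and these points are its partial derivatives. Our regularity assumption is that, for some countable set $N\subset[0,L]$,
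\begin{equation}\label{D}
\Sigma_\xi(t,x)\text{ and }\Sigma_\eta(t,x)\text{ are single points whenever }t\geq0\text{ and }x\notin N.\tag{\textbf{D}}
\end{equation}
It holds if $\psi\in C^1(\overline Q)$. For a fixed obstacle it also holds if $\psi$ is piecewise $C^1$, or if $\psi'$ has bounded variation. Under \eqref{D}, the data are called \emph{admissible} if
\begin{equation}\label{I}
u_0\in H^1_0(0,L),\quad u_1\in L^2(0,L),\quad u_0\geq\psi(0,\cdot),\quad u_1\geq\psi_t(0,\cdot)\ \text{ a.e.\ on }\{u_0=\psi(0,\cdot)\}.\tag{\textbf{I}}
\end{equation}

\begin{definition}\label{def:slopes}
The obstacles $\psi_k$ \emph{converge to $\psi$ with their slopes} if $\psi_k\to\psi$ locally uniformly in $\overline Q$, and the following statement and its mirror statement hold. If $c_1\leq\psi_\xi\leq c_2$ near a compact set $K\subset\overline Q$ and $\delta>0$, then $c_1-\delta\leq\partial_\xi\psi_k\leq c_2+\delta$ near $K$ for all large $k$.
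\end{definition}

This is the case, for example, if $\psi_k\to\psi$ and $\nabla\psi_k\to\nabla\psi$ uniformly.

\subsection{Weak solutions and the impact law}\label{sub:solutions}

\begin{definition}
A \emph{weak solution} to \eqref{eq:problem} is a function
\[
u\in L^\infty_{\mathrm{loc}}([0,\infty);H^1_0(0,L))\cap W^{1,\infty}_{\mathrm{loc}}([0,\infty);L^2(0,L))
\]
such that $u\geq\psi$, and $\mu\coloneqq u_{tt}-u_{xx}$ is a non-negative Radon measure in $Q$ that vanishes on $\{u>\psi\}$.
\end{definition}

Functions in this class are locally H\"older continuous in $\overline Q$, so the set of \emph{contact points} $\{u=\psi\}$ is closed. The next lemma gives a meaning to the velocities before and after an impact.

\begin{lemma}\label{lem:monotone}
Let $u$ be a weak solution. Then $\mu(R)=2D_Ru$ for every rectangle $R\subset Q$, and $u(\cdot,\eta)$ is locally absolutely continuous for every $\eta$. For a.e.\ $\xi$ the following holds.
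\begin{enumerate}[label=(\roman*)]
\item The derivative $u_\xi(\xi,\eta)$ exists for all rational $\eta$ with $(\xi,\eta)\in Q$, and is non-decreasing in $\eta$. We denote its left and right limits at a real $\eta$ by $V_-(\xi,\eta)$ and $V_+(\xi,\eta)$.
\item The Stieltjes measure $dV(\xi,\cdot)$ is concentrated on contact points.
\end{enumerate}
Moreover $\mu=2\,dV(\xi,\cdot)\,d\xi$, and for each fixed $\eta$ we have $V_-=V_+=u_\xi$ for a.e.\ $\xi$.
\end{lemma}

\begin{proof}
Mollification gives $\mu(R)=2D_Ru$ when $\mu(\partial R)=0$. Since $u$ is continuous, it follows that $\mu$ does not charge characteristic segments, and the identity holds for all $R$. In particular $D_Ru\geq0$. Hence, for $\eta_0<\eta<\eta_1$, the increments of $u(\cdot,\eta)$ lie between those of $u(\cdot,\eta_0)$ and those of $u(\cdot,\eta_1)$. Absolute continuity holds for a.e.\ $\eta$, and therefore for every $\eta$. This gives (i) and
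\begin{equation}\label{eq:increment}
D_Ru=\int_{\xi_0}^{\xi_1}\big(u_\xi(\xi,\eta_1)-u_\xi(\xi,\eta_0)\big)\,d\xi .
\end{equation}
Letting $\eta_0\uparrow\eta$ and $\eta_1\downarrow\eta$ along the rationals proves the last assertion. By \eqref{eq:increment}, the measures $\mu$ and $2\,dV\,d\xi$ then agree on rectangles, so they are equal. This implies (ii).
\end{proof}

\begin{definition}\label{def:solution}
Let $e\in[0,1]$. A weak solution is an \emph{$e$-solution} if, for a.e.\ $\xi$,
\begin{equation}\label{eq:law}
\frac{V_+(P)+eV_-(P)}{1+e}\in\Sigma_\xi(P)
\end{equation}
at every point $P=(\xi,\eta)\in Q$ with $V_+(P)>V_-(P)$, and if the mirror statement holds. It \emph{has data} $(u_0,u_1)$ if $(u(t),u_t(t))\to(u_0,u_1)$ in $H^1_0\times L^2$ as $t\downarrow0$ outside a null set.
\end{definition}

The same definitions apply on a bounded time interval. Where $\psi$ is $C^1$, the two conditions read
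\[
V_+-\psi_\xi=-e(V_--\psi_\xi),\qquad W_+-\psi_\eta=-e(W_--\psi_\eta).
\]
On a spacelike curve of impacts their half sum is Newton's law \eqref{eq:newton}. The interval in \eqref{eq:law} only matters at corners of the obstacle.

\subsection{Main results}\label{sub:results}
The first result concerns existence and the balance of energy. We write $[V]=V_+-V_-$ and $[W]=W_+-W_-$.

\begin{theorem}\label{th:existence}
Let $e\in[0,1]$, let $\psi$ satisfy \eqref{L} and \eqref{D}, and let $(u_0,u_1)$ satisfy \eqref{I}. Then there is an $e$-solution in $Q$ with data $(u_0,u_1)$. Every such solution satisfies
\begin{equation}\label{eq:balance}
\partial_t\Big(\frac{u_t^2+u_x^2}{2}\Big)-\partial_x(u_tu_x)=\Big(\psi_t-\frac{1-e}{4(1+e)}\big([V]+[W]\big)\mathbf 1_{\{x\notin N\}}\Big)\mu\qquad\text{in }\mathcal D'(Q).
\end{equation}
If the obstacle is fixed, then $E(t)\leq E_0$ for a.e.\ $t$. If in addition $e=1$, then \eqref{eq:conservation} holds and
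\[
E(t)=E_0\qquad\text{for a.e.\ }t>0.
\]
\end{theorem}

\begin{remark}[External forces]
Suppose that the equation is $u_{tt}-u_{xx}=\mu+f$ with $f\in C(\overline Q)$. The solution $G$ to $G_{tt}-G_{xx}=f$ with zero initial and boundary data is in $C^1(\overline Q)$. Applying Theorem \ref{th:existence} to $u-G$ and $\psi-G$ gives a solution that obeys the impact law. For a static load $f\in L^1(0,L)$, such as gravity, one takes $G\in H^1_0$ with $-G''=f$. For $e=1$ and a fixed obstacle, the conserved energy is then $E-\int fu\,dx$.
\end{remark}

\begin{remark}[Radial solutions in $\R^3$]\label{rem:radial}
Assumption \eqref{L} lets the obstacle touch the string at its ends. This covers the radial obstacle problem for a function $v$ in a ball of $\R^3$, with a fixed radial $C^1$ obstacle $\phi$ that is non-positive on the boundary. Indeed, $u=rv$ and $\psi=r\phi$ reduce that problem to \eqref{eq:problem}, the energy of $v$ is $4\pi E$, and the centre is removable because it has zero $H^1$ capacity. Hence energy-conserving solutions exist in this case too.
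\end{remark}

The second result says that the impact law survives weak convergence.

\begin{theorem}\label{th:stability}
Let $\psi_k$ converge to $\psi$ with their slopes, let $e_k\to e$, and let $T_k\to\infty$. Let $u_k$ be an $e_k$-solution on $(0,T_k)$ with obstacle $\psi_k$. Suppose that the energies are bounded on bounded time intervals, uniformly in $k$.
\begin{enumerate}[label=(\roman*)]
\item A subsequence of $u_k$ converges locally uniformly in $\overline Q$, and every such limit $u$ is an $e$-solution with obstacle $\psi$.
\item Suppose also that $e_k=1$, that $\psi_k$ and $\psi$ are fixed and satisfy \eqref{D}, and that the $u_k$ have data converging in $H^1_0\times L^2$ to admissible data $(u_0,u_1)$. Then $u$ has data $(u_0,u_1)$, and the subsequence converges strongly in $H^1((0,T)\times(0,L))$ for every $T$.
\end{enumerate}
\end{theorem}

The last result shows that Schatzman's uniqueness theorem does not extend to all smooth obstacles.

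\begin{theorem}\label{th:nonuniqueness}
There are $L>0$, a fixed obstacle $\psi\in C^\infty([0,L])$, and data $u_0,u_1\in C_c^\infty(0,L)$ with $u_0>\psi$ on $[0,L]$, such that for every $e\in[0,1]$ there are at least two $e$-solutions with these data. In particular, there are two solutions to \eqref{eq:problem}, \eqref{eq:conservation} with the same data and with constant energy.
\end{theorem}

\section{The impact law in integrated form}\label{sec:law}

In this section we rewrite \eqref{eq:law} in terms of the values of $u$, see Proposition \ref{prop:integrated}. We then derive the energy balance in Proposition \ref{prop:energy}.

Given a rectangle $R\subset Q$ and constants such that
\begin{equation}\label{eq:slopes}
c_1\leq\psi_\xi\leq c_2\qquad\text{near }R,
\end{equation}
we define the incoming and the outgoing profile by
\[
\Fin(s)=u(\xi_0+s,\eta_0)-c_2s,\qquad\Fout(s)=u(\xi_1-s,\eta_1)+c_1s,\qquad0\leq s\leq\xi_1-\xi_0 .
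\]
We first show that a characteristic can meet the obstacle only when the constraint is active in both first order inclusions driven by these profiles.

\begin{lemma}\label{lem:contact}
Let $u$ be a weak solution, assume \eqref{eq:slopes}, and let $(\xi,\eta)\in R$ be a contact point. Then
\begin{equation}\label{eq:contact}
\begin{aligned}
u(\xi,\eta_0)-u(\xi',\eta_0)&\leq c_2(\xi-\xi')&&\text{for }\xi_0\leq\xi'\leq\xi,\\
u(\xi',\eta_1)-u(\xi,\eta_1)&\geq c_1(\xi'-\xi)&&\text{for }\xi\leq\xi'\leq\xi_1.
\end{aligned}
\end{equation}
Equivalently, $\Fin=(\Fin)_*$ at $s=\xi-\xi_0$, and $\Fout=(\Fout)_*$ at $s=\xi_1-\xi$.
\end{lemma}

\begin{proof}
Rectangular increments of $u$ are non-negative, and $u\geq\psi$ with equality at $(\xi,\eta)$. For $\xi'\leq\xi$ this gives
\[
u(\xi,\eta_0)-u(\xi',\eta_0)\leq u(\xi,\eta)-u(\xi',\eta)\leq\psi(\xi,\eta)-\psi(\xi',\eta)\leq c_2(\xi-\xi').
\]
For $\xi'\geq\xi$ it gives
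\[
u(\xi',\eta_1)-u(\xi,\eta_1)\geq u(\xi',\eta)-u(\xi,\eta)\geq\psi(\xi',\eta)-\psi(\xi,\eta)\geq c_1(\xi'-\xi).\qedhere
\]
\end{proof}

Next, any number of impacts along a characteristic obey the same bounds as a single impact.

\begin{lemma}\label{lem:segment}
Let $u$ be an $e$-solution. For a.e.\ $\xi$, relation \eqref{eq:law} holds at all contact points of the characteristic, and the following is true for every segment $S=\{\xi\}\times[\eta_0,\eta_1]\subset Q$. Let $c_1\leq\psi_\xi\leq c_2$ near $S$, and put $a=V_-(\xi,\eta_0)$ and $b=V_+(\xi,\eta_1)$. If $S$ contains a contact point, then
\begin{equation}\label{eq:segment}
(1+e)c_1\leq b+ea\leq(1+e)c_2 .
\end{equation}
In all cases,
\begin{equation}\label{eq:forward}
0\leq b-a\leq2(c_2-a)^+,\qquad\abs b\leq\abs a+2\Lambda,\qquad b=a\ \text{ if $S$ has no contact point}.
\end{equation}
\end{lemma}

\begin{proof}
Take $\xi$ as in Lemma \ref{lem:monotone} and Definition \ref{def:solution}, and let $P=(\xi,\eta)$ be a contact point. Apply \eqref{eq:contact} in small rectangles around $P$ with rational $\eta_0,\eta_1$. Differentiating in $\xi'$ and shrinking the rectangle, we find
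\[
V_-(P)\leq\max\Sigma_\xi(P),\qquad V_+(P)\geq\min\Sigma_\xi(P).
\]
Hence \eqref{eq:law} holds at $P$ also when $V_+(P)=V_-(P)$.

If $S$ has no contact point, then $b=a$ by Lemma \ref{lem:monotone}(ii). Otherwise let $P'$ and $P''$ be its first and last contact points. Then $a=V_-(P')$ and $b=V_+(P'')$, and monotonicity gives
\[
V_+(P')+eV_-(P')\leq b+ea\leq V_+(P'')+eV_-(P'').
\]
This proves \eqref{eq:segment}. In this case $a\leq b\leq(1+e)c_2-ea$, which gives the first estimate in \eqref{eq:forward}. The choice $c_2=\Lambda$ gives the second.
\end{proof}

\begin{proposition}\label{prop:integrated}
A weak solution is an $e$-solution if and only if
\begin{equation}\label{eq:integrated}
D_Ru\leq(1+e)\,\cR[\Fin],\qquad e\,D_Ru\leq(1+e)\,\cR[\Fout]
\end{equation}
for every rectangle $R\subset Q$ and all $c_1,c_2$ satisfying \eqref{eq:slopes}, and the mirror statement holds.
\end{proposition}

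\begin{proof}
Let $u$ be an $e$-solution. Put $a(\xi)=u_\xi(\xi,\eta_0)$ and $b(\xi)=u_\xi(\xi,\eta_1)$. Let $Z$ be the compact set of those $\xi\in[\xi_0,\xi_1]$ for which $\{\xi\}\times[\eta_0,\eta_1]$ contains a contact point. By \eqref{eq:increment} and Lemma \ref{lem:segment},
\[
D_Ru=\int_Z(b-a)\,d\xi .
\]
For a.e.\ $\xi\in Z$, the two inequalities in \eqref{eq:segment} can be written as
\begin{align*}
b-a&\leq(1+e)(c_2-a)=-(1+e)\,\Fin'(\xi-\xi_0),\\
e(b-a)&\leq(1+e)(b-c_1)=-(1+e)\,\Fout'(\xi_1-\xi).
\end{align*}
We integrate over $Z$. By Lemma \ref{lem:contact} we may apply \eqref{eq:records} to both right-hand sides, and \eqref{eq:integrated} follows.

Conversely, assume \eqref{eq:integrated}. Let $\xi$ be as in Lemma \ref{lem:monotone}, and let $P=(\xi,\eta)$ be a jump point of $V$. Then $P$ is a contact point. Let $c_1\leq\psi_\xi\leq c_2$ near $P$, take rational $\eta_0<\eta<\eta_1$ close to $\eta$, and put $a=u_\xi(\xi,\eta_0)$ and $b=u_\xi(\xi,\eta_1)$. We use the first inequality in \eqref{eq:integrated} on $[\xi,\xi+s]\times[\eta_0,\eta_1]$, and the second on $[\xi-s,\xi]\times[\eta_0,\eta_1]$. Dividing by $s$ and letting $s\downarrow0$, we get
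\[
b-a\leq(1+e)(c_2-a)^+,\qquad e(b-a)\leq(1+e)(b-c_1)^+ .
\]
By \eqref{eq:contact} we have $a\leq c_2$ and $b\geq c_1$, so the positive parts can be dropped. Therefore
\[
(1+e)c_1\leq b+ea\leq(1+e)c_2.
\]
We let $\eta_0\uparrow\eta$ and $\eta_1\downarrow\eta$, and then intersect over all such intervals $[c_1,c_2]$. This gives \eqref{eq:law}.
\end{proof}

To compute the energy at corners of the obstacle and at the ends of the string, we need traces on vertical lines.

\begin{lemma}\label{lem:traces}
Let $u$ be an $e$-solution. Then $\mu$ is finite on bounded subsets of $Q$, and the following holds.
\begin{enumerate}[label=(\roman*)]
\item For every $x_0\in(0,L)$, the function $u(\cdot,x_0)$ is locally absolutely continuous, and
\[
2\frac{d}{dt}u(t,x_0)=(V_-+W_+)(t,x_0)=(V_++W_-)(t,x_0)\qquad\text{for a.e.\ }t.
\]
\item As $x$ tends to $0$ or to $L$, the functions $V(\cdot,x)$ and $W(\cdot,x)$ converge in $L^2_{\mathrm{loc}}(0,\infty)$. Their limits are the limits along characteristics, and they satisfy $V+W=0$.
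\end{enumerate}
\end{lemma}

\begin{proof}
Every point of $(t_0,t_0+L/2)\times(0,L)$ is joined to the line $t=t_0$ by a characteristic segment in $Q$. By \eqref{eq:forward} and its mirror statement, for a.e.\ $t_0$ the $\mu$-measure of this strip is at most
\[
2\int_0^L\big(2\Lambda+\abs V+\abs W\big)(t_0,x)\,dx .
\]
Hence $\mu$ is finite on bounded sets.

Let $x_0\in[0,L)$. For a.e.\ $t$, the monotone limits
\[
V^r(t)=\lim_{s\downarrow0}V(t-s,x_0+s),\qquad W^r(t)=\lim_{s\downarrow0}W(t+s,x_0+s)
\]
exist. On a compact interval of positive times, the $L^1$ distance between each function and its limit is at most $\mu((0,T)\times(x_0,x_0+s])$ for a suitable $T$, and this tends to zero. Translations are continuous in $L^1$, so $V(\cdot,x)\to V^r$ and $W(\cdot,x)\to W^r$ in $L^1_{\mathrm{loc}}$ as $x\downarrow x_0$. Passing to the limit in $2u_t=V+W$, we obtain
\[
2\frac{d}{dt}u(t,x_0)=V^r+W^r.
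\]
If $x_0>0$, then $V^r=V_-$ and $W^r=W_+$. The limit from the left gives the other identity in (i).

If $x_0=0$, we find $W^r=-V^r$. Apply \eqref{eq:forward} starting from a slightly earlier time at which $V\in L^2(0,L)$. It shows that $V(t-s,s)$ is dominated, for small $s$, by a locally square integrable function of $t$. The mirror statement gives $\abs{W(t+s,s)}\leq\abs{V^r(t)}+2\Lambda$. Both limits therefore hold in $L^2_{\mathrm{loc}}$. The end $x=L$ is symmetric.
\end{proof}

\begin{proposition}\label{prop:energy}
Assume \eqref{D}. Every $e$-solution satisfies \eqref{eq:balance}. If the obstacle is fixed and the solution has data $(u_0,u_1)$, then $E(t)\leq E_0$ for a.e.\ $t$, with equality when $e=1$.
\end{proposition}

\begin{proof}
Let $\overline V=(V_++V_-)/2$ and $\overline W=(W_++W_-)/2$. The chain rule for monotone functions gives $d(V^2)=2\overline V\,dV$ on a.e.\ characteristic. The variation of $V^2$ on a segment is at most the sum of its values at the end points, so it is locally integrable in $\xi$. Integrating in $\xi$ gives $\partial_\eta(V^2)=2\overline V\mu$. Likewise $\partial_\xi(W^2)=2\overline W\mu$. Thus
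\begin{equation}\label{eq:production}
\partial_t\Big(\frac{u_t^2+u_x^2}{2}\Big)-\partial_x(u_tu_x)=\frac{\partial_\eta(V^2)+\partial_\xi(W^2)}{4}=\frac{\overline V+\overline W}{2}\,\mu .
\end{equation}

By Lemma \ref{lem:monotone}, $\mu$ does not charge the union of a null family of characteristics. By Lemma \ref{lem:segment}, both \eqref{eq:law} and its mirror statement therefore hold $\mu$-a.e. At points with $x\notin N$ they give
\[
\overline V=\psi_\xi-\frac{1-e}{2(1+e)}[V],\qquad\overline W=\psi_\eta-\frac{1-e}{2(1+e)}[W].
\]
Since $\psi_\xi+\psi_\eta=2\psi_t$, the right-hand sides of \eqref{eq:production} and \eqref{eq:balance} agree on $\{x\notin N\}$.

On a line $x=x_0\in N\cap(0,L)$, the measure $\mu$ equals $[V]\,dt$. The derivative of $(u-\psi)(\cdot,x_0)$ vanishes a.e.\ on the zero set of this function. Lemma \ref{lem:traces}(i) then gives $\overline V+\overline W=2\psi_t$ at $\mu$-a.e.\ point of the line. As $N$ is countable, \eqref{eq:balance} follows.

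Finally, the flux $u_tu_x=(V^2-W^2)/4$ tends to zero in $L^1_{\mathrm{loc}}(0,\infty)$ at both ends, by Lemma \ref{lem:traces}(ii). For a fixed obstacle, integration of \eqref{eq:balance} in $x$ gives $E'\leq0$ in $\mathcal D'(0,\infty)$, with equality if $e=1$. Since $E(t)\to E_0$ as $t\downarrow0$ outside a null set, the proof is complete.
\end{proof}

\section{Stability}\label{sec:stability}

This section contains the proof of Theorem \ref{th:stability}. The first part follows quickly from Proposition \ref{prop:integrated}.

\begin{proof}[Proof of Theorem \ref{th:stability}(i)]
The energy bound makes the $u_k$ uniformly H\"older continuous on bounded sets. A subsequence thus converges locally uniformly to a function $u$ in the energy class, and the gradients converge weakly in $L^2$ on bounded sets. Clearly $u\geq\psi$ and $u_{tt}-u_{xx}\geq0$. On a compact subset of $\{u>\psi\}$ we have $u_k>\psi_k$ for large $k$, so $u_{tt}-u_{xx}$ vanishes on $\{u>\psi\}$. Hence $u$ is a weak solution.

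Let $R,c_1,c_2$ satisfy \eqref{eq:slopes}, and let $\delta>0$. For large $k$, the function $u_k$ satisfies \eqref{eq:integrated} with the constants $e_k$, $c_1-\delta$ and $c_2+\delta$. All terms in \eqref{eq:integrated} are continuous under uniform convergence. Letting $k\to\infty$ and then $\delta\to0$, we obtain \eqref{eq:integrated} for $u$. By Proposition \ref{prop:integrated}, $u$ is an $e$-solution.
\end{proof}

For the initial data we use a lemma that allows impacts at $t=0$, because the approximations of Section \ref{sec:existence} may have them.

\begin{lemma}\label{lem:data}
Let $u_k\to u$ be as in Theorem \ref{th:stability}(i), and assume \eqref{D} for $\psi$. Let $(u_{0,k},u_{1,k})$ converge in $H^1_0\times L^2$ to admissible data $(u_0,u_1)$, where $u_{0,k}=u_k(0)$. Suppose that \eqref{eq:forward} and its mirror statement hold for $u_k$ also on segments that start at $t=0$, with initial values $u_{1,k}+u_{0,k}'$ and $u_{1,k}-u_{0,k}'$ respectively. Then $u$ has data $(u_0,u_1)$.
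\end{lemma}

\begin{proof}
We work in the variables $(t,x)$. Let $V_0=u_1+u_0'$, and let $c(y,\tau)$ be the essential supremum of $\psi_\xi$ within distance $2\tau$ of $(0,y)$. The initial values converge strongly and the gradients converge weakly. Using Definition \ref{def:slopes} and dominated convergence, we pass to the limit in \eqref{eq:forward} and find
\begin{equation}\label{eq:initial}
0\leq V(t,y-t)-V_0(y)\leq2\big(c(y,\tau)-V_0(y)\big)^+
\end{equation}
for a.e.\ $(t,y)$ with $0<t<\min\{\tau,y\}$.

For a.e.\ $y$ with $u_0(y)=\psi(0,y)$ we have $u_0'(y)=\psi_x(0,y)$, and so $V_0(y)\geq\psi_\xi(0,y)$ by \eqref{I}. By \eqref{D}, the right-hand side of \eqref{eq:initial} then tends to zero with $\tau$. If instead $u_0(y)>\psi(0,y)$, a fixed neighbourhood of $(0,y)$ contains no contact point of $u_k$ for large $k$. By the last assertion in \eqref{eq:forward}, $V(t,x)=V_0(x+t)$ near $(0,y)$. Thus $V(t,y-t)\to V_0(y)$ as $t\downarrow0$ for a.e.\ $y$, and \eqref{eq:initial} provides a square integrable majorant.

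It remains to consider $V(t,x)$ for $L-t<x<L$, where the characteristic has been reflected once. By \eqref{eq:forward} and Lemma \ref{lem:traces}(ii),
\[
\abs{V(t,x)}\leq\abs{(u_1-u_0')(2L-x-t)}+4\Lambda
\]
there, so the $L^2$ norm of this part tends to zero. Hence $V(t,\cdot)\to V_0$ in $L^2(0,L)$. The argument for $W$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:stability}(ii)]
Since $u_k$ has data $(u_{0,k},u_{1,k})$, the monotone limits of $\partial_\xi u_k$ and $\partial_\eta u_k$ along characteristics as $t\downarrow0$ are $u_{1,k}\pm u_{0,k}'$. Hence \eqref{eq:forward} extends to $t=0$, and Lemma \ref{lem:data} shows that $u$ has data $(u_0,u_1)$. By Proposition \ref{prop:energy}, the energies of $u_k$ and $u$ are constant in time and equal to those of their data. The $L^2$ norms of the gradients on $(0,T)\times(0,L)$ therefore converge, and the weak convergence is strong.
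\end{proof}

\section{Existence of solutions}\label{sec:existence}

We solve the problem exactly for suitable piecewise affine obstacles and data, and then apply Section \ref{sec:stability}. Here \emph{piecewise affine} means continuous, with finitely many polygonal pieces in each bounded set.

The building block is an explicit formula for a flat obstacle. For $e=1$ it is a version of the formula of Bamberger and Schatzman \cite{BS}, and the map $A\mapsto A-2A_*$ that appears in it is Pitman's transform \cite{Pitman}. The validity of the formula of \cite{BS} for the Cauchy problem is delicate, see \cite{FF}. We use it only with data on characteristics, where it can be checked directly.

\begin{lemma}\label{lem:goursat}
Let $z=A(\xi)+B(\eta)$ on a rectangle $R$, with $A$ and $B$ piecewise affine. Assume that $z\geq0$ on the two lower sides $\xi=\xi_0$ and $\eta=\eta_0$. Then
\[
g\coloneqq z+(1+e)\big(A_*(\xi)+B_*(\eta)\big)^-
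\]
is piecewise affine, non-negative, and equal to $z$ on the lower sides. For all but finitely many $\xi$, the function $g_\xi(\xi,\cdot)$ is either constant or has one jump. The jump occurs at a zero of $g$, and goes from $A'(\xi)<0$ to $-eA'(\xi)$. The mirror statement also holds.
\end{lemma}

\begin{proof}
We have $z\geq A_*+B_*$, so $g\geq0$. On the lower sides $A_*+B_*\geq0$, so $g=z$ there. The functions $A_*$ and $B_*$ are piecewise affine, and hence so is $g$.

Apart from finitely many $\xi$, there are two cases. If $A_*$ is constant near $\xi$, then $g_\xi=A'(\xi)$ for all $\eta$. Otherwise $A=A_*$ and $A'<0$ near $\xi$. Discarding finitely many more $\xi$, we may assume that $-A(\xi)$ is not the value of $B_*$ at a break point or an end point. Then $A(\xi)+B_*(\cdot)$ has at most one zero. If it has none, $g_\xi(\xi,\cdot)$ is constant. At a zero, $B_*$ is strictly decreasing, so $B=B_*$ and $g=0$. Before this point $g_\xi=A'$, and after it $g_\xi=A'-(1+e)A'=-eA'$.
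\end{proof}

\begin{proof}[Proof of Theorem \ref{th:existence}]
The statements about energy are contained in Proposition \ref{prop:energy}. We construct the solution in four steps.

\emph{Step 1: the approximate obstacle and data.} Let $h>0$ be such that $L/(2h)$ is an integer. The lines $\xi\in h\mathbb Z$ and $\eta\in h\mathbb Z$ divide the plane into diamonds. The lines $x=0$ and $x=L$ cut some of them in half, and we call the halves in $\overline Q$ \emph{lateral} triangles. We cut every other diamond along its horizontal diagonal, into a \emph{lower} and an \emph{upper} triangle. This triangulates $\overline Q$, and the initial line consists of bases of upper triangles.

Let $\psi_h$ be the piecewise affine interpolant of $\psi$ on this mesh, minus $h^{1/4}$. Each triangle has one side in each characteristic direction. Thus $\partial_\xi\psi_h$ and $\partial_\eta\psi_h$ are difference quotients of $\psi$ in the same directions, and $\psi_h$ converges to $\psi$ with its slopes as $h\to0$.

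Let $u_{0,h}$ be the interpolant of $u_0$ at the nodes $2h\mathbb Z$, and let $u_{1,h}$ be the average of $u_1$ on each cell. These data converge to $(u_0,u_1)$ in $H^1_0\times L^2$, and $u_{0,h}\geq\psi_h(0,\cdot)$.

\emph{Step 2: the approximate solution.} We define a piecewise affine function $u_h\geq\psi_h$ on one triangle at a time, going forward in time.

On a lower triangle, $u_h$ is already known on the two characteristic sides. We apply Lemma \ref{lem:goursat} on the diamond, with $z=u_h-\psi_h$ on these sides, and set $u_h=\psi_h+g$ in the triangle.

On an upper triangle, we know $u_h$ and the incoming velocity on the base, either from the triangle below or from the data. We split the base into finitely many intervals on which the position is affine and the velocity is constant. On the characteristic triangle above one such interval, let $z$ be the affine function with these Cauchy data, minus $\psi_h$. We set
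\[
u_h=\psi_h+z+(1+e)z^- .
\]
Note that $z\geq0$ on the interval. If $z^-\not\equiv0$, then $z<0$ at the apex, and so $z_\xi<0$ and $z_\eta<0$. In that case the gradient of $u_h-\psi_h$ passes from $\nabla z$ to $-e\nabla z$ across the line $z=0$. This line may be the base itself, and then the incoming value is understood relative to the gradient of $\psi_h$ in the upper triangle. The rest of the upper triangle is a finite union of rectangles, which we fill in successively by Lemma \ref{lem:goursat}.

On a lateral triangle we ignore the obstacle and solve the wave equation with the boundary condition. At $x=0$ this gives $u_h=A(\xi)-A(\eta)$, where $A$ is the trace of $u_h$ on the lower side. The end $x=L$ is symmetric. The construction can continue as long as $u_h>\psi_h$ on the lateral triangles.

Consider a characteristic $\xi=\mathrm{const}$, outside a finite exceptional set. The function $V_h=\partial_\xi u_h$ does not jump where the characteristic crosses a side $\eta=\mathrm{const}$, since it is the tangential derivative there. By construction, $V_h$ is therefore a non-decreasing step function. Its jumps occur at contact points and satisfy
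\[
(V_h)_++e(V_h)_-=(1+e)\,\partial_\xi\psi_h,
\]
where the derivative of $\psi_h$ is taken in a triangle containing the point. The mirror statement holds as well. Since $\partial_{tt}u_h-\partial_{xx}u_h=\partial_\eta V_h$, the function $u_h$ is an $e$-solution with obstacle $\psi_h$. By considering the last jump on a segment, we see that \eqref{eq:forward} holds in the region already constructed, including on segments that start at $t=0$.

\emph{Step 3: uniform bounds.} Fix $T>0$. Let $w_h$ solve the wave equation without obstacle, with zero boundary values and data $(u_{0,h},u_{1,h})$. Follow a characteristic backward from a time $t\leq T$, reflecting it at the ends. It has at most $2+T/L$ straight pieces, and $\partial_\xi u_h=-\partial_\eta u_h$ at each reflection. By \eqref{eq:forward},
\[
\abs{\partial_\xi u_h}\leq\abs{\partial_\xi w_h}+C_T,\qquad\abs{\partial_\eta u_h}\leq\abs{\partial_\eta w_h}+C_T,
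\]
with $C_T$ independent of $h$. This bounds the energy of $u_h$ on $(0,T)$. Integrating along the lower side of a lateral triangle and using the Cauchy--Schwarz inequality, we also get $\abs{u_h}\leq C_T\sqrt h$ on that triangle. On the other hand, $\psi_h\leq C_Th-h^{1/4}$ there, by \eqref{L}. For small $h$ we thus have $u_h>\psi_h$ on each lateral triangle up to time $T$. By induction, $u_h$ is defined up to a time $T_h$ that tends to infinity as $h\to0$.

\emph{Step 4: the limit.} By Theorem \ref{th:stability}(i), a subsequence of $u_h$ converges to an $e$-solution in $Q$ with obstacle $\psi$. By Lemma \ref{lem:data}, it has data $(u_0,u_1)$.
\end{proof}

\section{Non-uniqueness for a smooth obstacle}\label{sec:nonuniqueness}

For a point mass above a floor, uniqueness can fail under a smooth time-dependent force, through impacts that accumulate backward in time \cite{S78,Ballard}. We borrow that pattern, but we have no force at our disposal. Instead, we let a free wave graze the obstacle along a curve, and we add a sequence of small bumps under spacelike arcs of this curve. A hit on one bump lifts the string over the next bump, but not over the one after that. The string can then hit either the even bumps or the odd ones.

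\begin{proof}[Proof of Theorem \ref{th:nonuniqueness}]
After a translation, the string occupies $(-4,4)$ and the initial time is $t=-1$.

\emph{Step 1: the free wave.} Let $n_0$ be a large integer, and for $n\geq n_0$ set
\[
r_n=4^{-n},\qquad\ell_n=2^{-n^2},\qquad\gamma_n=2^{-n^2-6n}.
\]
We have $\gamma_n\ell_n=2^{-2n^2-6n}$, $\gamma_{n-1}^2=2^{-2n^2-8n+10}$ and $\gamma_{n-2}^2=2^{-2n^2-4n+16}$. Hence, for large $n$,
\begin{equation}\label{eq:scales}
\gamma_{n-1}^2<\tfrac1{16}\gamma_n\ell_n,\qquad\tfrac12\gamma_n^2+18\gamma_n\ell_n\leq\tfrac12\gamma_{n-2}^2 .
\end{equation}
Choose $\varphi_0\in C_c^\infty(3/4,3)$ with $\varphi_0(s)=4-s$ on $[1,2]$. Choose $p_0\in C_c^\infty(1,2)$ with $0\leq p_0\leq1$ and $p_0=1$ on $[5/4,7/4]$. Define
\[
\varphi(s)=\sum_{n\geq n_0}\ell_n\varphi_0(s/r_n),\qquad p(s)=\sum_{n\geq n_0}\gamma_n^2\,p_0(s/r_n).
\]
In each sum the supports are disjoint, and the coefficients decay faster than any power of $r_n$. So $\varphi,p\in C_c^\infty(\R)$. For large $n_0$ we have $\abs\varphi\leq1/20$, $\abs{\varphi'}\leq1/2$ and $p<1/100$. Consider the free wave
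\[
w=\frac{\xi^2}{2}-\int_0^\eta\varphi(s)\,ds
\]
and the smooth global coordinates $(s,\theta)$ given by
\[
\xi=\varphi(s)+\theta,\qquad\eta=s+\theta .
\]
Here $x=\varphi(s)-s$ depends only on $s$, and $t=2\varphi(s)-x+2\theta$. We have $\partial_\theta w=0$ at $\theta=0$, and $\partial_\theta^2w=1-\varphi'(\eta)\geq1/2$. Let $m(x)$ be the value of $w$ at $\theta=0$. Then $m$ is smooth, and
\begin{equation}\label{eq:valley}
w\geq m(x)+\frac{\theta^2}{4},\qquad m'(x)=w_x\big|_{\theta=0}=\varphi(s).
\end{equation}

\emph{Step 2: the data and the obstacle.} Let $(u_0,u_1)$ be the pair $(w,w_t)$ at $t=-1$, multiplied by a function in $C_c^\infty(-4,4)$ that equals $1$ on $[-3,3]$. Let $\chi\in C_c^\infty(-1/2,1/2)$ satisfy $0\leq\chi\leq1$ and $\chi=1$ on $[-1/4,1/4]$. With $s=s(x)$, set
\[
\psi(x)=\chi(x)\big(m(x)+p(s)\big)-\big(1-\chi(x)\big)K .
\]
We take $K$ larger than $\abs{m+p}$ on $[-1/2,1/2]$, and larger than the sup norm of every $v\in H^1_0(-4,4)$ with $\frac12\int\abs{v'}^2\leq E_0$. At $t=-1$ and $\abs x\leq1/2$ we have $\abs\theta\geq1/5$. Hence $u_0>\psi$ by \eqref{eq:valley}.

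Define the compact sets
\[
Z_n=\{r_n\leq s\leq2r_n,\ \abs\theta\leq2\gamma_n\}.
\]
For large $n_0$ they lie in $\{0<t<1,\ \abs x<1/4\}$, and in characteristic variables
\[
Z_n\subset R_n\coloneqq[\ell_n,4\ell_n]\times[0.9\,r_n,2.1\,r_n].
\]
For $P=(\xi,\eta)$, let $C(P)=\{\xi'\leq\xi,\ \eta'\leq\eta\}$ be its backward cone. If $P\in R_n$, then $C(P)$ contains $R_j$ for $j>n$ and is disjoint from $R_j$ for $j<n$. Moreover, $\abs{p'}\leq C\gamma_n^2/r_n\leq\gamma_n/2$ on $[r_n,2r_n]$. By \eqref{eq:valley},
\begin{equation}\label{eq:slopeZ}
\psi'(x)=\varphi(s)-\frac{p'(s)}{1-\varphi'(s)}\leq\xi+3\gamma_n\qquad\text{on }Z_n .
\end{equation}

\emph{Step 3: lowering the obstacle.} Fix $e\in[0,1]$ and $k\geq n_0$, and put $\delta_k=\gamma_k^2/2$. By Theorem \ref{th:existence}, there is an $e$-solution $u_k$ with obstacle $\psi-\delta_k$ and data $(u_0,u_1)$. Let $\mu_k$ be its reaction. The energy of $u_k$ is at most $E_0$, so by the choice of $K$ there is no contact where $\abs x\geq1/2$. D'Alembert's formula gives
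\begin{equation}\label{eq:duhamel}
u_k(P)=w(P)+\tfrac12\mu_k(C(P))\qquad\text{for }\abs t\leq1,\ \abs x\leq1 .
\end{equation}
In particular $u_k\geq w$ there. By \eqref{eq:valley}, a contact point with $t\leq1$ satisfies $\theta^2/4+\delta_k\leq p(s)$. It therefore belongs to some $Z_n$ with $n_0\leq n\leq k$. Put
\[
J_n=\tfrac12\mu_k(Z_n)=D_{R_n}u_k,\qquad S_n=\delta_k+\sum_{j>n}J_j .
\]
By \eqref{eq:duhamel}, the distance from the string to the obstacle at $P\in Z_n$ is
\begin{equation}\label{eq:gap}
u_k-(\psi-\delta_k)=w-m-p+S_n+\tfrac12\mu_k\big(C(P)\cap Z_n\big).
\end{equation}

\emph{Step 4: the impulse given by one bump.} We claim that
\begin{enumerate}[label=(\alph*)]
\item $J_n\leq18\gamma_n\ell_n$;
\item if $S_n>\gamma_n^2$, then $J_n=0$;
\item if $S_n\leq\gamma_n^2/2$, then $J_n\geq\gamma_n\ell_n/16$.
\end{enumerate}

For (a), consider a characteristic $\xi\in[\ell_n,4\ell_n]$. Along it, $V=\partial_\xi u_k$ starts from $w_\xi=\xi$ and is non-decreasing. For a.e.\ $\xi$, Lemma \ref{lem:segment} and \eqref{eq:slopeZ} give, at each contact point in $Z_n$,
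\[
V_+=(1+e)\psi'-eV_-\leq(1+e)(\xi+3\gamma_n)-e\xi\leq\xi+6\gamma_n .
\]
So $dV(\xi,\cdot)$ gives mass at most $6\gamma_n$ to $Z_n$. Integration in $\xi$ proves (a).

For (b), note that $w-m-p\geq-\gamma_n^2$ on $Z_n$. If $S_n>\gamma_n^2$, then \eqref{eq:gap} is positive on $Z_n$, and there is no contact.

For (c), let $P$ be a point with $\theta=0$ and $s/r_n\in[5/4,7/4]$. There $w-m-p=-\gamma_n^2$. Since \eqref{eq:gap} is non-negative,
\[
\tfrac12\mu_k\big(C(P)\cap Z_n\big)\geq\gamma_n^2/2 .
\]
A point of $C(P)\cap Z_n$ with coordinates $(s',\theta')$ has $s'\leq s+2\gamma_n$. On $[r_n,2r_n]$ the function $\varphi$ is decreasing, with $\abs{\varphi'}\leq1/2$, so $\varphi(s')+\theta'\geq\varphi(s)-3\gamma_n$. Thus $C(P)\cap Z_n$ lies in the band $\xi(P)-3\gamma_n\leq\xi\leq\xi(P)$. As $P$ varies, $\xi(P)$ covers an interval of length $\ell_n/2$. We can therefore choose at least $\ell_n/(8\gamma_n)$ points $P$ whose values of $\xi$ are $4\gamma_n$ apart. Their bands are disjoint, and summing over them proves (c).

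\emph{Step 5: conclusion.} Call $n$ \emph{active} if $S_n\leq\gamma_n^2/2$. The index $k$ is active, because $S_k=\delta_k$. Let $n>n_0$ be active. By (c) and \eqref{eq:scales},
\[
S_{n-1}\geq J_n\geq\gamma_n\ell_n/16>\gamma_{n-1}^2,
\]
so $J_{n-1}=0$ by (b). If $n\geq n_0+2$, then (a) and \eqref{eq:scales} give
\[
S_{n-2}=S_n+J_n\leq\tfrac12\gamma_n^2+18\gamma_n\ell_n\leq\tfrac12\gamma_{n-2}^2,
\]
so $n-2$ is active. By induction,
\[
D_{R_{n_0}}u_k\geq\frac{\gamma_{n_0}\ell_{n_0}}{16}\quad\text{if $k-n_0$ is even},\qquad D_{R_{n_0}}u_k=0\quad\text{if $k-n_0$ is odd}.
\]
We now let $k\to\infty$ along each parity. Theorem \ref{th:stability}(i) gives two $e$-solutions with obstacle $\psi$. They have different increments on $R_{n_0}$, so they are distinct. For $t\leq0$ every $u_k$ equals the solution without obstacle, so both limits have data $(u_0,u_1)$. For $e=1$, both conserve energy by Proposition \ref{prop:energy}.
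\end{proof}

\end{document}
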